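\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{rem}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
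\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title{Dimers and M-Curves: Limit Shapes From Harmonic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the direct limit shape problem for dimer models on polygons. For arbitrary Harnack data and any polygon with extremal boundary values, we show that the Legendre transform of the limiting height function is the unique harmonic map from the M-curve to the building of $GL_d(\Ftwo)$ with explicit boundary values. This map determines a covering of the M-curve and a differential on it, which parametrize the liquid region, the arctic curves and the height function.

For the hexagon the target reduces to a tripod. We remove the admissibility hypothesis of Bobenko and Bobenko and classify the limit shapes for all quasi-periodic weights. Besides the ramified and unramified double covers there is a third phase, with a disconnected liquid region. On the regular hexagon it is absent for odd periods, and for even periods it fills an open set of weights in every genus.
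\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Overview and Main Results}

The height function of a large dimer model concentrates near a deterministic limit shape. By the variational principle \cite{CKP,KOS,Ku1}, this is the minimizer $h$ of the surface tension functional
\begin{equation}\label{eq:I}
I_\sigma(f)=\int_\Omega\sigma(\nabla f)
\end{equation}
with given boundary values. The function $\sigma$ is read off from a spectral curve. If $\Omega$ is a suitable polygon, the graph of $h$ has flat pieces, the frozen and gas regions, and a curved piece over the liquid region. They are separated by arctic curves.

For uniform lozenge tilings of polygons with $3d$ sides, Kenyon and Okounkov \cite{KO} described $h$ through a rational curve inscribed in the polygon. Astala, Duse, Prause and Zhong \cite{ADPZ}, who also point out a gap in the minimality argument of \cite{KO}, treated general periodic models. They showed that on oriented natural polygons $\nabla h$ is a proper map on the liquid region, and that the arctic curves are algebraic. Kenyon and Prause \cite{KP} showed that the tangent planes of $h$ move harmonically with the slope, see also \cite{Ku2}. Together these results say that the liquid region is a finite covering of one half of the spectral curve. They do not say which covering it is.

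The answer is known when the degree is one. The Aztec diamond was solved for periodic weights by Berggren and Borodin \cite{BeBo} and for quasi-periodic weights by Bobenko and Bobenko \cite{BB}. Berggren, Borodin and George \cite{BBG} found and solved its analogues for arbitrary Newton polygons.

For the hexagon the degree is two. The approach of \cite{BB} starts from a double cover that is assumed to be \emph{admissible}, and shows that it produces the minimizer. The weights obtained in this way form a set of full dimension. The direct problem, to find the cover from the weights, is left open there, as is the case of more general polygons. Orthogonal polynomials have settled the hexagon for special weights of small period \cite{CDKL,Kui,vHK}. For general weights, the position of the cut that defines the cover is named in \cite{vHK} as a central question.

This paper makes two contributions. First, we solve the direct problem for all Harnack data and all polygons with extremal boundary values. There is no restriction on the genus, the Newton polygon, or the number and order of the sides. For each slope $s$ we record the heights of the mountain passes of $h(z)-\ip sz$, together with the information which peaks they join. This gives a point $\Phi(s)$ of a building. Theorem~\ref{thm:harmonic} states that $\Phi$ is the unique harmonic map with certain explicit boundary values. Theorem~\ref{thm:shape} recovers from $\Phi$ the covering, the differential $d\zeta_3$, and the formulas of \cite{BB} for the liquid region and the height function. For polygons of Kenyon--Okounkov type, Theorem~\ref{thm:cyclic} reads the residues of $d\zeta_3$ off the sides.

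Second, we give the complete classification for the hexagon, see Theorem~\ref{thm:hex}. For any weights exactly one of three cases occurs. Two are the ramified and unramified cases of \cite{BB}, including the wall between them. In the third the cover is trivial and the liquid region has two components. It was seen in a model of genus zero in \cite{CDKL}. We give a necessary and sufficient criterion for it and show that it occurs on open sets of weights in every genus. So the admissible covers of \cite{BB} do not exhaust the limit shapes, even after taking their closure.

The proof does not verify a candidate. We approximate $h$ by solutions of uniformly elliptic equations, apply Morse theory to them, and pass to the limit in holomorphic data. Neither an extension of the dual height function nor the regularity theory of \cite{DS,ADPZ} is needed. Several ingredients are borrowed. The harmonicity of the individual critical values is the observation of \cite{KP}. The model of the building goes back to \cite{GI}, and the link between harmonic maps to buildings and spectral covers to \cite{GS}, see also \cite{KNPS}. For the tripod, the differential inequalities in Proposition~\ref{prop:dirichlet} are those of Conti, Terracini and Verzini \cite{CTV}.

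For $d\ge 2$ the covering is in general characterized by a Dirichlet problem and not by a closed formula. We do not study fluctuations. For uniform lozenge tilings of polygons see \cite{Hu}.

\section{The Dimer Model}

We recall the setting of \cite{BBS,BB}, for an arbitrary Newton polygon.

\subsection*{Harnack data.}
Let $\calR$ be an M-curve of genus $g$ with antiholomorphic involution $\tau$ and real ovals $X=X_0\sqcup\dots\sqcup X_g$. Let $\calR_+$ be one closed half of $\calR$ and $\calR_+^\circ$ its interior. \emph{Harnack data} consist of $\calR$, a finite set $\calT\subset X_0$ of train track parameters, and two differentials $d\zeta_1,d\zeta_2$. These are real on $X$, have imaginary periods, and have only simple poles, which lie in $\calT$. Their residue vectors, added in the order of $X_0$, trace a convex polygon.

Such data define quasi-periodic Fock weights \cite{Fock,BCT,BBS}. The surface tension of every doubly periodic model with a two-dimensional Newton polygon arises in this way \cite{KOS}. We use only the following known properties, see \cite{Kri,BBS,BB}.

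\begin{itemize}
\item[(F1)] The differentials $d\zeta_1,d\zeta_2$ have no common zero, and their ratio lies in $\R\cup\{\infty\}$ exactly on $X$.
\item[(F2)] The map $s=\frac1\pi(-\im\zeta_2,\im\zeta_1)$ is a diffeomorphism from $\calR_+^\circ$ onto $\Delta^\circ\setminus\calG$. Here $\Delta$ is the Newton polygon, and $\calG$ is the set of $g$ \emph{gas points}, the constant values of $s$ on $X_1,\dots,X_g$. The values of $s$ on the arcs of $X_0\setminus\calT$ form the set $\calP\subset\partial\Delta$ of \emph{frozen points}, which contains the vertices. The limit values of $s$ at $\alpha\in\calT$ fill the segment between two consecutive frozen points.
\item[(F3)] The surface tension $\sigma$ is continuous and convex on $\Delta$. On $\Delta^\circ\setminus\calG$ it is real analytic with positive definite Hessian, and $\nabla\sigma=(\re\zeta_1,\re\zeta_2)$. Its subdifferential has nonempty interior at the points of $\calP\cup\calG$ and is empty on $\partial\Delta\setminus\calP$.
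\end{itemize}

We identify $\calR_+^\circ$ with $\Delta^\circ\setminus\calG$. For $z=(u,v)\in\R^2$ put
\begin{equation}\label{eq:omega}
\omega_z=u\,d\zeta_2-v\,d\zeta_1,\qquad\text{so that}\qquad \tfrac1\pi\im\omega_z=-\ip z{ds}.
\end{equation}
By (F1), $z\mapsto\omega_z(P)$ is a real linear isomorphism onto $T_P^*\calR$ for each $P\in\calR_+^\circ$.

\subsection*{Superharmonic functions.}
Differentiating (F3) shows that $\det D^2\sigma=\pi^2$ and that the metric $D^2\sigma$ induces the conformal structure of $\calR$. For functions on $\Delta$ we write
\[
\nabla\varphi\cdot\nabla\psi:=\ip{\cof(D^2\sigma)\nabla\varphi}{\nabla\psi},\qquad
\calD(\varphi,\psi):=\int_\Delta\nabla\varphi\cdot\nabla\psi\,ds .
\]
Thus $\calD$ is $\pi$ times the Dirichlet form of $\calR_+$. The pointwise Hessian of a convex function is locally integrable. So $\calD(\varphi,\psi)$ is finite if both functions are Lipschitz and one has compact support in $\Delta^\circ$.

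We call a Lipschitz function $\varphi$ on an open set $U\subset\Delta^\circ$ \emph{superharmonic} if $\calD(\varphi,\psi)\ge0$ for all Lipschitz $\psi\ge0$ with compact support in $U$. It is \emph{harmonic} if $\pm\varphi$ are superharmonic. By the integrability of $D^2\sigma$, it suffices to test with functions that are constant near each gas point. On $\calR_+$ the condition has two parts. The function is superharmonic in the usual sense, and its averages over concentric circles around $X_i$, $i\ge1$, do not increase as the circles move away from the oval.

\subsection*{Boundary conditions.}
A \emph{polygon} is a bounded domain $\Omega\subset\R^2$ whose boundary consists of finitely many disjoint simple closed broken lines. Its set of corners is $Z$, and the angle $\pi$ is allowed. Put $H(t)=\max_{s\in\Delta}\ip st$.

\begin{definition}
A continuous function $h_b$ on $\partial\Omega$ is \emph{extremal} if each side can be directed by a unit vector $t$ so that $\partial_th_b=H(t)$ along it.
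\end{definition}

The polygons of \cite{KO,ADPZ,BB,BBG} carry such boundary values. Throughout, $h_b$ is extremal and \emph{feasible}. The latter means that the space $\Lip_\Delta(\Omega,h_b)$ of Lipschitz functions with gradient in $\Delta$ and boundary values $h_b$ is not empty. Let $h_-$ and $h_+$ be its smallest and largest elements. If $\Omega$ has holes, the heights on them are part of the data.

The \emph{limit shape} $h$ is the minimizer of \eqref{eq:I} in $\Lip_\Delta(\Omega,h_b)$. It is unique by \cite[Proposition~4.5]{DS}. For quasi-periodic weights it is the limiting height function in the regularized sense of \cite{BBS}. The \emph{liquid region} $\calL$ is the set of points near which $h$ is $C^1$ with gradient in $\Delta^\circ\setminus\calG$.

For $s\in\Delta^\circ$ the function $h_b-\ip s\cdot$ is strictly increasing along each directed side. Its sets of local maxima and minima on $\partial\Omega$ are therefore sets of corners $Z_+$ and $Z_-$ that do not depend on $s$. They have the same cardinality $m$. We put
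\[
V=H_1(\overline\Omega,Z_+;\Ftwo),\qquad d=\dim V=m-\chi(\Omega).
\]
For the Aztec diamond $d=1$, and for the hexagon $d=2$.

\section{The Height Function of a Polygon}

\subsection{The Building}
A \emph{valuation} on $V$ is a function $\mu:V\to\R\cup\{+\infty\}$ that is infinite only at $0$ and satisfies $\mu(e+e')\ge\min(\mu(e),\mu(e'))$. It is the same as a filtration of $V$ by the subspaces $\{\mu\ge t\}$. The set $\calB$ of all valuations is the building of $V$. For $d=1$ it is a line, and for $d=2$ it is the product of a line and a tripod.

A basis $e_1,\dots,e_d$ \emph{splits} $\mu$ if $\mu(\sum_{j\in I}e_j)=\min_{j\in I}\mu(e_j)$ for all $I$. Any two filtrations have a common splitting basis. The numbers $c_j=\mu(e_j)$ do not depend on the basis, up to order, and are called the \emph{weights} of $\mu$.

For a subspace $W\subset V$ let $\deg_W\mu$ be the sum of the weights of $\mu|_W$. In a splitting basis
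\begin{equation}\label{eq:deg}
\deg_W\mu=\min_I\sum_{j\in I}c_j ,
\end{equation}
where $I$ runs over the index sets for which the coordinate projection $W\to\Ftwo^I$ is bijective. Indeed, for such $I$ we have $\dim(W\cap\{\mu\ge t\})\le\#\{j\in I: c_j\ge t\}$. Equality holds for all $t$ if $I$ is the set of pivots in Gaussian elimination, with coordinates ordered by increasing weight.

A map $\Phi:\Delta\to\calB$ is \emph{Lipschitz} if the function $\Phi(e):s\mapsto\Phi(s)(e)$ is Lipschitz for every $e\ne0$. Its ordered weights $c_j$ are then Lipschitz, and its energy on a compact set $K\subset\Delta^\circ$ is
\[
\calE_K(\Phi)=\sum_j\int_K\nabla c_j\cdot\nabla c_j\,ds .
\]

\begin{definition}
A Lipschitz map $\Phi:\Delta\to\calB$ is \emph{harmonic} if $\calE_K(\Phi)\le\calE_K(\Psi)$ for every compact $K\subset\Delta^\circ$ and every Lipschitz map $\Psi$ that equals $\Phi$ outside $K$.
\end{definition}

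In terms of $\calR_+$, the map is constant on each oval $X_i$, $i\ge1$, and these constants are free to vary.

\subsection{The Legendre Transform}
For a continuous function $F$ on $\overline\Omega$, a set $Z'\subset Z$ and a class $e\in H_1(\overline\Omega,Z';\Ftwo)$ put
\[
\mu_F(e)=\sup_{\gamma}\,\min_{\gamma}F,
\]
where $\gamma$ runs over the chains that represent $e$. This is a valuation, and it is $1$-Lipschitz in $F$ for the uniform norm. If $\Omega$ is simply connected, its value on a path between two corners is the height of the mountain pass between them. With $Z'=Z_+$, the \emph{Legendre transform} of $f\in\Lip_\Delta(\Omega,h_b)$ is the Lipschitz map
\[
\Phi_f:\Delta\to\calB,\qquad \Phi_f(s)=\mu_{f-\ip s\cdot}.
\]

Its boundary values do not depend on $f$. To see this, let $\nu$ be the outer normal of an edge of $\Delta$. Let $\Gamma_\nu$ be the graph obtained from $\partial\Omega$ by adding all chords of $\Omega$ that start at a corner and are parallel to $\nu$. Its vertices lie on $\partial\Omega$. We write $\widetilde Z$ for the finite set of vertices of all the graphs $\Gamma_\nu$.

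\begin{lemma}\label{lem:boundary}
Let $s$ lie on the edge with outer normal $\nu$, and let $F=f-\ip s\cdot$ with $f\in\Lip_\Delta(\Omega,h_b)$. For $Z'\subset Z$ and $0\ne e\in H_1(\overline\Omega,Z';\Ftwo)$,
\[
\mu_F(e)=\max_\gamma\,\min_{w\in\gamma}\big(h_b(w)-\ip sw\big),
\]
where $\gamma$ runs over the sets of edges of $\Gamma_\nu$ that represent $e$, and $w$ over the vertices of $\gamma$.
\end{lemma}

\begin{proof}
Call the direction $-\nu$ upwards. Then $F$ is nondecreasing upwards and affine on the sides. So it is monotone on each edge of $\Gamma_\nu$, which gives the inequality $\ge$.

The graph cuts $\Omega$ into trapezoids, possibly degenerate, with vertical walls and with upper sides on $\partial\Omega$. Up to an arbitrarily small error in $\min F$, a representative of $e$ consists of finitely many arcs, each lying in one trapezoid and ending on its walls. Replace such an arc by the path that climbs from its initial point to the upper side, follows the vertical projection of the arc, and descends to its final point. This preserves the class and does not decrease $\min F$. The new chain lies in $\Gamma_\nu$, so it is homologous to a set of edges contained in its support.
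\end{proof}

We denote this explicit piecewise affine map by $\Phi_b:\partial\Delta\to\calB$.

\subsection{The KO Map and the Limit Shape}

\begin{theorem}\label{thm:harmonic}
For any Harnack data and any polygon with feasible extremal boundary values, there is exactly one harmonic map $\Phi:\Delta\to\calB$ with boundary values $\Phi_b$. It is the Legendre transform of the limit shape.
\end{theorem}

\begin{theorem}\label{thm:shape}
Let $\Phi$ be this harmonic map.
\begin{itemize}
\item[(a)] Off a finite subset of $\calR_+^\circ$, the weights of $\Phi$ can locally be numbered so that they are harmonic functions $c_1,\dots,c_d$. The coefficients of
\[
Q(\lambda)=\prod_{j=1}^d\big(\lambda-2\pi i\,\partial c_j\big)
\]
extend to meromorphic differentials of orders $1,\dots,d$ on $\calR$.
\end{itemize}
Write $Q=Q_0\prod_{y\in Y}(\lambda-\omega_y)$, where $Y$ is a finite multiset in $\R^2$ and $Q_0$ has no factor of this trivial form. Let $p:\hat\calR\to\calR$ be the normalization of the curve $Q_0=0$ in $T^*\calR$, and let $d\zeta_3$ be the differential $\lambda$ on $\hat\calR$. Put $\hat\calR_+^\circ=p^{-1}(\calR_+^\circ)$ and $\hat X=p^{-1}(X)$.
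\begin{itemize}
\item[(b)] The components of $\hat\calR$ are M-curves with real locus $\hat X$, and $p$ has no branch points on $X$. The differential $d\zeta_3$ is real on $\hat X$ and vanishes at the ramification points. Its poles are simple and lie over $\calT$. On $\hat\calR_+^\circ$ it has a primitive for which $\frac1\pi\im\zeta_3$ is the weight belonging to each sheet. If $\Omega$ is simply connected, all periods of $d\zeta_3$ are imaginary.
\item[(c)] For $P\in\hat\calR_+^\circ$ let $\calF(P)$ be the point $z=(u,v)$ with $\lambda(P)=\omega_z(p(P))$. Then $\calF$ is a real analytic diffeomorphism onto the liquid region, and
\begin{equation}\label{eq:h}
h(u,v)=\tfrac1\pi\im\big(-u\zeta_2+v\zeta_1+\zeta_3\big)(P),\qquad \nabla h(u,v)=s(p(P)).
\end{equation}
The map $\calF$ extends continuously to $\hat X$, and $\partial\calL=\calF(\hat X)$. With $d\zeta_j=f_j\,dt$ and $\Wr$ the Wronskian, the arctic curves are
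\begin{equation}\label{eq:arctic}
u=\frac{\Wr(f_1,f_3)}{\Wr(f_1,f_2)},\qquad v=\frac{\Wr(f_2,f_3)}{\Wr(f_1,f_2)} .
\end{equation}
\item[(d)] On $\Omega\setminus\overline\calL$ the function $h$ is piecewise affine, with finitely many affine functions $\ip{s^*}z+c$ as pieces. For each of them either $s^*\in\calG$ and $c$ is a weight of $\Phi(s^*)$, or $s^*\in\calP$ and $c=h_b(w)-\ip{s^*}w$ for some $w\in\widetilde Z$.
\end{itemize}
\end{theorem}

Away from the ramification points, $\calF(P)=(u,v)$ says that $-u\,d\zeta_2+v\,d\zeta_1+d\zeta_3$ vanishes at $P$. So $\calF$ is the KO map of \cite{BB}. The curve $\hat\calR$ may be disconnected or empty. Uniqueness in Theorem~\ref{thm:harmonic} is proved in the next section, and everything else in Section~\ref{sec:proof}.

\section{The Dirichlet Principle}

\begin{proposition}\label{prop:dirichlet}
A Lipschitz map $\Phi:\Delta\to\calB$ is harmonic if and only if
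\begin{equation}\label{eq:criterion}
\deg_W\Phi\ \text{is superharmonic for all }W\subset V,\quad\text{and}\quad\deg_V\Phi\ \text{is harmonic}.
\end{equation}
Two harmonic maps that agree on $\partial\Delta$ are equal.
\end{proposition}

\begin{proof}
We use repeatedly that two Lipschitz functions have the same gradient almost everywhere on the set where they agree. Since $V$ has finitely many bases, we may therefore compute separately on the sets where a fixed basis is splitting.

Let $\Phi$ be harmonic, let $W\subset V$, and let $\psi\ge0$ be a test function. For $\eps>0$ put
\[
\Phi_\eps(e)=\max_{w\in W}\min\big(\Phi(e+w),\,\Phi(w)+\eps\psi\big).
\]
Take a basis that splits $\Phi(s)$ and contains a basis of $W$. It also splits $\Phi_\eps(s)$. The weights belonging to $W$ are raised by $\eps\psi$ and the others are unchanged. So the derivative of the energy at $\eps=0$ is $2\calD(\deg_W\Phi,\psi)$, and this must be nonnegative. For $W=V$ we can also use $\Phi-\eps\psi$. This proves \eqref{eq:criterion}.

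Conversely, let $\Phi$ satisfy \eqref{eq:criterion}, and let $\Psi$ be any Lipschitz map. Define the Lipschitz functions
\[
\gap_V\Psi=\min_V\Psi,\qquad \gap_W\Psi=\Big(\min_W\Psi-\max_{V\setminus W}\Psi\Big)_+\quad(0\ne W\ne V).
\]
Consider a set on which the basis $(e_j)$ splits both maps, and put $x_j=\Phi(e_j)$, $x_j'=\Psi(e_j)$. There $\gap_W\Phi$ and $\gap_W\Psi$ vanish unless $W$ is spanned by basis vectors. Moreover
\[
x_j=\sum_{W\ni e_j}\gap_W\Phi,\qquad x_j'=\sum_{W\ni e_j}\gap_W\Psi,
\]
and $\deg_W\Phi=\sum_{e_j\in W}x_j$ if $W$ is spanned by basis vectors. It follows that $\sum_jx_jx_j'=\sum_W\gap_W\Psi\,\deg_W\Phi$. Hence $D=\sum_j(x_j-x_j')^2$ is a well defined Lipschitz function on $\Delta$, and it vanishes only where $\Phi=\Psi$.

Let $\psi\ge0$ be Lipschitz and such that all $\psi_W=\psi\,(\gap_W\Psi-\gap_W\Phi)$ have compact support in $\Delta^\circ$. We claim that
\begin{equation}\label{eq:VI}
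\int\sum_j\nabla x_j\cdot\nabla\big(\psi(x_j'-x_j)\big)=\sum_{W\ne0}\calD(\deg_W\Phi,\psi_W)\ge0 .
\end{equation}
The equality follows from the formulas above. The term $W=V$ is zero. For $W\neq V$, choose a complement $W'$ and let $U=\{\gap_W\Phi>0\}$. On $U$ the subspace $W$ is a step of the filtration, so $\deg_W\Phi+\deg_{W'}\Phi=\deg_V\Phi$. Both summands are superharmonic, hence both are harmonic on $U$. The negative part of $\psi_W$ vanishes outside $U$, so it pairs to zero with $\deg_W\Phi$. The positive part gives a nonnegative contribution. This proves \eqref{eq:VI}.

If $\Psi=\Phi$ outside $K$, take $\psi=1$. Then \eqref{eq:VI} gives $\calE_K(\Psi)\ge\calE_K(\Phi)$, so $\Phi$ is harmonic.

Finally, let $\Phi,\Psi$ be harmonic and equal on $\partial\Delta$. Take $\psi=(D-\eps)_+$, and add \eqref{eq:VI} to the same inequality with $\Phi$ and $\Psi$ exchanged:
\[
\int\psi\sum_j\nabla(x_j'-x_j)\cdot\nabla(x_j'-x_j)+\frac12\,\calD(\psi,\psi)\le0 .
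\]
Hence $\psi=0$ for every $\eps>0$, and $\Phi=\Psi$.
\end{proof}

\section{Proof of the Limit Shape Theorems}\label{sec:proof}

\subsection{Two Lemmas}
The first lemma computes mountain pass values. For disjoint $Z',Z''\subset Z$ we use the intersection pairing modulo $2$ between $H_1(\overline\Omega,Z')$ and $H_1(\overline\Omega,Z'')$.

\begin{lemma}\label{lem:crossing}
Let $\gamma_1,\dots,\gamma_r$ be paths with ends in $Z'$ and $\gamma_1^*,\dots,\gamma_r^*$ paths with ends in $Z''$. Suppose that $F\ge c_j$ on $\gamma_j$, that $F\le c_j$ on $\gamma_j^*$, and that $\gamma_j\cdot\gamma_j^*=1$. Suppose also that $\gamma_i$ and $\gamma_j^*$ are disjoint whenever $i\ne j$ and $c_i\ge c_j$. Then the classes $[\gamma_j]$ are independent, and $\mu_F(\sum_{j\in I}[\gamma_j])=\min_{j\in I}c_j$.
\end{lemma}

\begin{proof}
Let $e=\sum_{j\in I}[\gamma_j]$ with $I\ne\emptyset$, and let $l\in I$ have the smallest $c_l$. Clearly $\mu_F(e)\ge c_l$. Since $e\cdot\gamma_l^*=1$, we have $e\neq0$, and every representative of $e$ meets $\gamma_l^*$. So $\mu_F(e)\le c_l$.
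\end{proof}

\begin{lemma}\label{lem:slopes}
Almost everywhere $\nabla h\in\Delta^\circ\cup\calP$.
\end{lemma}

\begin{proof}
The largest extension is $h_+(z)=\min(h_b(y)+H(z-y))$, where $y$ runs over the boundary points with $[y,z]\subset\overline\Omega$. Slide a minimizing $y$ along its side, against the direction $t$. Since $\partial_th_b=H(t)$ and $H$ is sublinear, the expression does not increase. We stop when the segment $[y,z]$ contains a corner $w$, and find $h_+(z)=h_b(w)+H(z-w)$. So $\nabla h_+$ is almost everywhere a vertex of $\Delta$. This settles the set $\{h_-=h_+\}$.

If $h_-(z_0)<h_+(z_0)$, take an affine function with slope in $\Delta^\circ$ and with value at $z_0$ strictly between these two numbers. Its median with $h_-$ and $h_+$ is a function $f\in\Lip_\Delta(\Omega,h_b)$ with $\nabla f\in\Delta^\circ$ near $z_0$. The quotients
\[
\eps^{-1}\big(\sigma(\nabla h+\eps(\nabla f-\nabla h))-\sigma(\nabla h)\big)
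\]
are bounded above and decrease as $\eps\downarrow0$. Where $\nabla f\in\Delta^\circ$ and $\nabla h\in\partial\Delta\setminus\calP$ they tend to $-\infty$, because $\sigma$ has no subgradient at $\nabla h$ \cite[Theorem~23.3]{Ro}. By minimality of $h$ this set has measure zero.
\end{proof}

\subsection{Regularization}

\begin{lemma}\label{lem:reg}
There are functions $\sigma_k\in C^\infty(\R^2)$, domains $\Omega_k$, homeomorphisms $\iota_k:\overline\Omega\to\overline{\Omega_k}$ and functions $h_k\in C^\infty(\Omega_k)\cap C^1(\overline{\Omega_k})$ with the following properties.
\begin{itemize}
\item[(i)] Each $\sigma_k$ has a bounded, uniformly positive definite Hessian, and $\Div\nabla\sigma_k(\nabla h_k)=0$. On any compact subset of $\Delta^\circ\setminus\calG$ we have $\sigma_k=\sigma$ for large $k$.
\item[(ii)] Outside the $\delta_k$-neighborhood of $Z$, where $\delta_k\to0$, the map $\iota_k$ is the identity and $h_k=h_b$ on the boundary. The curve $\partial\Omega_k$ is smooth except for convex corners at $\iota_k(Z_\pm)$. On each closed boundary arc between consecutive corners, directed from $\iota_k(Z_-)$ to $\iota_k(Z_+)$, we have $\partial_th_k\ge H(t)$.
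\item[(iii)] $h_k\circ\iota_k\to h$ uniformly, and $\nabla h_k\to\nabla h$ almost everywhere.
\end{itemize}
\end{lemma}

\begin{proof}
Add a constant so that $\sigma\ge0$, and put $\sigma=+\infty$ outside $\Delta$.

\emph{The integrands.} The functions $\sigma^\eps(s)=\min_{s'}(\sigma(s')+|s-s'|^2/2\eps)$ are convex with bounded Hessian, and they increase to $\sigma$ as $\eps\downarrow0$. The convergence is uniform on $\Delta$ and smooth on compact subsets of $\Delta^\circ\setminus\calG$. Mollify $\sigma^\eps$, add a small multiple of $|s|^2$, and interpolate with $\sigma$ by a cutoff supported in $\Delta^\circ\setminus\calG$. Choosing first the cutoff and then the small parameters, we obtain $\sigma_k$ as in (i), with $\sigma_k\ge\sigma^{1/k}$ on $\R^2$ and $\sigma_k\le\sigma+1/k$ on $\Delta$.

\emph{The domains.} Near each corner, $\partial\Omega$ is a graph over a line. If a corner in $Z_\pm$ is not convex, replace a piece of this graph by a tent pointing out of $\Omega$. Prescribe affine boundary values $b$ on the two sides of the tent. Take the value at the apex so large (for $Z_+$) or so small (for $Z_-$) that $\partial_tb\ge H(t)$ on both sides. All extrema are now convex corners. Round off every other corner by mollifying the graph and the boundary values together. The inequality $\partial_tb\ge H(t)$ survives, because $H$ is convex and homogeneous.

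We do this once and then shrink the modification to size $\delta$. The new domain is the image of $\Omega$ under a map $\iota$ that is the identity outside the $\delta$-neighborhood of $Z$. The Lipschitz constants of $\iota^{\pm1}$ and $b$ do not depend on $\delta$. So $h$ can be changed near $Z$ into a function with boundary values $b$, whose Lipschitz constant does not depend on $\delta$. For small $\delta=\delta_k$, the $W^{1,2}$ minimizer $h_k$ of $\int\sigma_k(\nabla f)$ with boundary values $b$ therefore satisfies
\begin{equation}\label{eq:upper}
\int_{\Omega_k}\sigma_k(\nabla h_k)\le I_\sigma(h)+o(1).
\end{equation}

\emph{Regularity.} By the classical theory \cite{LU}, $h_k$ is continuous on $\overline{\Omega_k}$ and smooth away from the corners. It solves the uniformly elliptic equation $\tr(AD^2h_k)=0$ with $A=D^2\sigma_k(\nabla h_k)$. Place a corner at the origin, let $n$ be its unit bisector, and let $l$ be the affine function that agrees with $b$ on its two straight sides. For small $\kappa>0$ the function $\ip nz-\kappa|z|$ is comparable to $|z|$ in the corner, and $\tr(AD^2\,\cdot\,)$ applied to it is at most $-\mathrm{const}/|z|$. So its power $1+\beta$ is a supersolution for small $\beta>0$. Hence $h_k-l=O(|z|^{1+\beta})$, and the scaled gradient estimates give $\nabla h_k-\nabla l=O(|z|^\beta)$. Thus $h_k\in C^1(\overline{\Omega_k})$.

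\emph{Convergence.} By \eqref{eq:upper} the Dirichlet integrals of $h_k\circ\iota_k$ are bounded. These functions satisfy the maximum principle on subdomains and have equi-Lipschitz boundary values. By the Courant--Lebesgue lemma they are equicontinuous. Along a subsequence they converge uniformly to some $h_\infty$, and $\nabla h_k$ generates a Young measure $(\vartheta_z)$ with barycenter $\nabla h_\infty$. Using $\sigma_k\ge\sigma^\eps$ for large $k$ and then letting $\eps\to0$, we get
\[
\int_\Omega\sigma(\nabla h_\infty)\le\int_\Omega\int\sigma\,d\vartheta_z\,dz\le I_\sigma(h).
\]
So $h_\infty=h$, and Jensen's inequality is an equality for almost all $z$. At every point of $\Delta^\circ\cup\calP$, (F3) provides a supporting plane that touches the graph of $\sigma$ only there. By Lemma~\ref{lem:slopes}, $\vartheta_z$ is therefore a point mass for almost all $z$. So $\nabla h_k\to\nabla h$ in measure, and almost everywhere along a subsequence.
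\end{proof}

\subsection{Harmonicity}
Let $\Phi_k(s)$ be the valuation of $(h_k-\ip s\cdot)\circ\iota_k$ on $V$. The maps $\Phi_k$ are uniformly Lipschitz and converge uniformly to $\Phi_h$.

\begin{lemma}\label{lem:split}
There is a discrete set $C_k\subset\Delta^\circ$ such that the following holds locally on $\Delta^\circ\setminus C_k$. The function $F_s=h_k-\ip s\cdot$ has exactly $d$ critical points $z_j(s)$. They are nondegenerate saddles and depend smoothly on $s$. A fixed basis of $V$ splits $\Phi_k(s)$, with weights $c_j(s)=F_s(z_j(s))$. These satisfy $\Div(\cof(D^2\sigma_k)\nabla c_j)=0$.
\end{lemma}

\begin{proof}
Put $M=D^2h_k$. From $\tr(AM)=0$ we get $MAM=-\det M\,\cof A$. So $\nabla h_k$ is antiholomorphic for the metric $\cof A$ on $\Omega_k$ and the metric $D^2\sigma_k$ on $\R^2$. Unless $h_k$ is affine, $\nabla h_k$ is therefore open, $M$ has isolated zeros, and $\det M<0$ elsewhere.

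Let $s\in\Delta^\circ$. Orient $\partial\Omega_k$ with $\Omega_k$ on the left, and let $\theta$ be the angle from the tangent to $\nabla F_s$. By (ii), along each boundary arc $\theta$ stays in one interval $(l\pi-\frac\pi2,l\pi+\frac\pi2)$ with $l\in\mathbb Z$. At each of the $2m$ corners, $\theta$ drops by less than $\pi$ and $\cos\theta$ changes sign, so $l$ drops by one. The tangent turns by $2\pi\chi(\Omega)$ in total. So $\nabla F_s$ has total winding number $\chi(\Omega)-m=-d$. Thus $\nabla h_k$ is proper over $\Delta^\circ$, its critical values there form a discrete set $C_k$, and every other $s$ has exactly $d$ preimages. (If $h_k$ is affine, its slope lies outside $\Delta^\circ$ and $d=0$.)

Fix $s_0\in\Delta^\circ\setminus C_k$. By the Morse lemma, for $s$ near $s_0$ there are two short arcs that cross transversally at $z_j(s)$ and depend continuously on $s$. Off the saddle, $F_s>c_j(s)$ on the first and $F_s<c_j(s)$ on the second.

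All local maxima of $F_{s_0}$ on $\overline{\Omega_k}$ lie in $\iota_k(Z_+)$. So every component of $\{F_{s_0}>c_j(s_0)\}$ contains such a corner, and the first arc can be prolonged at both ends, inside this set, to $\iota_k(Z_+)$. The prolongations are compact, so they lie in $\{F_s>c_j(s)\}$ for $s$ near $s_0$. We obtain paths $\gamma_j(s)$ whose classes do not depend on $s$. In the same way the second arcs give paths $\gamma_j^*(s)$ with ends in $\iota_k(Z_-)$. If $c_i(s)\ge c_j(s)$, a common point of $\gamma_i(s)$ and $\gamma_j^*(s)$ must equal both $z_i(s)$ and $z_j(s)$. So Lemma~\ref{lem:crossing} applies, and the $d$ classes $[\gamma_j]$ form the required basis.

Finally $\nabla c_j=-z_j$ and $D^2c_j=-M^{-1}$. The cofactor matrix of a Hessian is divergence free, so
\[
\Div(\cof(D^2\sigma_k)\nabla c_j)=-\tr(\cof A\;M^{-1})=-\tr(AM)/\det M=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harmonic}]
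By \eqref{eq:deg} and Lemma~\ref{lem:split}, off $C_k$ the function $\deg_W\Phi_k$ is locally a minimum of finitely many solutions of $\Div(\cof(D^2\sigma_k)\nabla\,\cdot\,)=0$. So it is a weak supersolution there, and $\deg_V\Phi_k$ is a solution. These functions are Lipschitz, so the discrete set $C_k$ is removable.

Let $\psi\ge0$ be a test function that is constant near each gas point. For large $k$ we have $\sigma_k=\sigma$ near the support of $\nabla\psi$. Hence $\calD(\deg_W\Phi_k,\psi)\ge0$, with equality for $W=V$. These relations pass to the limit, since the functions converge uniformly with bounded gradients. By Proposition~\ref{prop:dirichlet}, $\Phi_h$ is harmonic and is determined by its boundary values. By Lemma~\ref{lem:boundary} these are $\Phi_b$.
\end{proof}

\subsection{The Covering}
We now prove Theorem~\ref{thm:shape}. Where $\sigma_k=\sigma$, the functions $c_j$ of Lemma~\ref{lem:split} are harmonic on $\calR$. By \eqref{eq:omega}, the holomorphic form $2\pi i\,\partial c_j$ has the value $\omega_{z_j(s)}(s)$ at $s$. So the coefficients of
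\[
Q^k(\lambda)=\prod_j\big(\lambda-\omega_{z_j(s)}(s)\big)
\]
are holomorphic. They are locally bounded, uniformly in $k$, and hence extend over $C_k$. At every $s$, the roots of $Q^k$ are the covectors $\omega_z(s)$ with $\nabla h_k(z)=s$.

Along a subsequence, $Q^k$ converges locally uniformly on $\calR_+^\circ$ to a polynomial $Q$. Its roots at $s$ are $\omega_{z_1}(s),\dots,\omega_{z_d}(s)$ for some points $z_j\in\overline\Omega$. Passing to the limit in Lemma~\ref{lem:split}, we find that
\begin{equation}\label{eq:weights}
\text{the weights of $\Phi(s)$ are }\ h(z_j)-\ip s{z_j},\quad j=1,\dots,d .
\end{equation}

\emph{Reflection.} As $s$ approaches $X\setminus\calT$, the forms $d\zeta_1,d\zeta_2$ become real while the $z_j$ stay bounded. So the roots of $Q$ stay bounded and become real. By the reflection principle the coefficients extend to $\calR\setminus\calT$. Near $\calT$ the roots grow at most like a simple pole, so the coefficients are meromorphic on $\calR$.

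Define $Q_0$, $Y$, $\hat\calR$ and $d\zeta_3$ from this $Q$ as in the theorem. All roots over $X$ are real, so $\hat X$ is the fixed set of the lifted involution. A real local map $t\mapsto t^l$ under which only real points have real images must have $l=1$. So $p$ is unramified over $X$. The statements in (b) on the poles, zeros and reality of $d\zeta_3=\lambda$ follow.

\emph{The KO map.} For $z\in\R^2$, substituting $\lambda=\omega_z$ gives a holomorphic differential $Q^k(\omega_z)$. It vanishes at $s$ exactly when $z\in\Omega_k$ and $\nabla h_k(z)=s$, so it has at most one zero. If $s\notin C_k$ this zero is simple, because $z_j(s)$ is a local diffeomorphism. This excludes only countably many $z$. By Hurwitz's theorem, for a dense set of $z\notin Y$ the differential $Q(\omega_z)$ has at most one zero in $\calR_+^\circ$, counted with multiplicity. Now $Q_0(\omega_z)$ never vanishes identically, and for $z\notin Y$ it has the same zeros as $Q(\omega_z)$. By continuity:
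\begin{center}
for every $z\in\R^2$, $Q_0(\omega_z)$ has at most one zero in $\calR_+^\circ$, and it is simple.
\end{center}

Let $L$ be the open set of those $z$ for which there is a zero, and call it $s(z)$. It depends real analytically on $z$. Simplicity shows that the curve $Q_0=0$ is reduced and smooth over $\calR_+^\circ$. In the trivialization $(z,s)\mapsto\omega_z(s)$ of $T^*\calR_+^\circ$, this curve is the graph of $z\mapsto s(z)$. Hence $\calF:\hat\calR_+^\circ\to L$ is a real analytic diffeomorphism. In particular each component of $\hat\calR$ is the double of a planar domain, and so is an M-curve.

By Hurwitz's theorem again, $\nabla h_k(z)\to s(z)$ locally uniformly on $L\setminus Y$. So $L\subset\Omega$ and $\nabla h(z)=s(z)$ on $L$. Each function in \eqref{eq:weights} therefore has the differential
\[
-\ip{z_j}{ds}=\tfrac1\pi\im\omega_{z_j}.
\]
This holds both on the sheets of $\hat\calR$ and for the constant points $z_j\in Y$. It proves (a), identifies $\frac1\pi\im\zeta_3$ with $h(\calF)-\ip s\calF$, and gives \eqref{eq:h}.

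\emph{Periods.} On $L$ we have
\[
\re d\zeta_3=d\re(u\zeta_2-v\zeta_1)+\re(\zeta_1\,dv-\zeta_2\,du).
\]
By (F3), off $Y$ the last form is the locally uniform limit of the closed forms $\partial_1\sigma_k(\nabla h_k)\,dv-\partial_2\sigma_k(\nabla h_k)\,du$. These are exact if $\Omega$ is simply connected. Then $\re\zeta_3$ is single valued on $\hat\calR_+^\circ$, and by reflection on $\hat\calR$. This completes (b).

\emph{Arctic curves.} Near a point of $\hat X$ take a real coordinate $t$ and write $d\zeta_j=f_j\,dt$. If the point lies over $\calT$, multiply all $f_j$ by $t$. Solving $f_3=uf_2-vf_1$ gives
\begin{equation}\label{eq:uv}
u=\frac{\im(\bar f_1f_3)}{\im(\bar f_1f_2)},\qquad v=\frac{\im(\bar f_2f_3)}{\im(\bar f_1f_2)} .
\end{equation}
Each of these imaginary parts is divisible by $\im t$, and on the real axis the quotient is the corresponding Wronskian. By (F1), $(f_1,f_2)\ne0$ and $f_2/f_1$ has no critical point on $X$. So $\Wr(f_1,f_2)\ne0$. Thus $\calF$ extends to $\hat X$ by \eqref{eq:arctic}, and $\partial L=\calF(\hat X)$ is a finite union of analytic curves and points. It remains to prove (d) with $L$ in place of $\calL$, and that $L=\calL$.

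\subsection{Frozen and Gas Regions}
If infinitely many $h_k$ are affine, then $h$ is affine with slope in $\calP$, and there is nothing to prove. Otherwise, for almost every $z\in\Omega$ and all large $k$, the point $z$ is a nondegenerate saddle of $F_k=h_k-\ip{s_k}\cdot$, where
\[
s_k=\nabla h_k(z)\notin C_k,\qquad s_k\to s^*=\nabla h(z)\in\Delta^\circ\cup\calP .
\]
Put $F=h-\ip{s^*}\cdot$. There are three cases.

If $s^*\in\Delta^\circ\setminus\calG$, then $Q(\omega_z)$ vanishes at $s^*$, so $z\in L\cup Y$.

If $s^*\in\calG$, then $F_k(z)$ is a weight of $\Phi_k(s_k)$. So $F(z)$ is a weight of $\Phi(s^*)$.

If $s^*\in\calP$, we claim that $F(z)\in F(\widetilde Z)$. Suppose not, and split the corners into $Z'=\{w\in Z:F(w)>F(z)\}$ and $Z''=Z\setminus Z'$. The maximum of $F_k$ over a component of $\{F_k>F_k(z)\}$ is attained on $\partial\Omega_k$. Since $F_k$ is affine on the unmodified parts of the sides, it is attained within $\delta_k$ of a corner $w$. For large $k$ we must have $w\in Z'$, and $F_k>F_k(z)$ on the whole boundary piece near $w$. So there is a path $\gamma$ through $z$ with ends in $\iota_k(Z')$, on which $F_k>F_k(z)$ except at $z$. In the same way there is a descending path with ends in $\iota_k(Z'')$ that crosses $\gamma$ at $z$. By Lemma~\ref{lem:crossing}, $F_k(z)$ is the value of $\mu_{F_k\circ\iota_k}$ on a nonzero class in $H_1(\overline\Omega,Z')$. By Lemma~\ref{lem:boundary}, all such values of $\mu_F$ lie in $F(\widetilde Z)$. Letting $k\to\infty$ gives a contradiction.

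Thus at almost every point of $\Omega\setminus\overline L$, the function $h$ agrees with one of the finitely many affine functions listed in (d). By continuity it does so at every point, and it is piecewise affine there.

Finally, $L\subset\calL$ by \eqref{eq:h}, and $\calL\subset\overline L$ by the first case. No point of $\partial L$ is liquid, because $\nabla h$ approaches $\partial\Delta\cup\calG$ at $\partial L$. So $L=\calL$, and Theorem~\ref{thm:shape} is proved. \qed

\section{Cyclic Polygons}

For the polygons of \cite{KO} and their analogues for other Newton polygons, the boundary values simplify.

A side has \emph{type} $E$, where $E$ is an edge of $\Delta$ with outer normal $\nu$, if it is parallel to $\nu$ and $\partial_\nu h_b=H(\nu)$. For such a side $S$ and for $s\in E$, the number
\[
c_S(s)=h_b(z)-\ip sz,\qquad z\in S,
\]
does not depend on $z$. A simply connected polygon is \emph{cyclic} if, going around it counterclockwise, the types of its sides run through the edges of $\Delta$ in clockwise order. It is \emph{flexible} if $h_-<h_+$ in $\Omega$.

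Consider a corner of a cyclic polygon, and let $\theta$ be the exterior angle at the corresponding vertex of $\Delta$. The boundary turns either by $\pi-\theta$, and then the corner is convex and lies in $Z_\pm$, or by $-\theta$, and then it is reflex and does not. Summing the turns shows that each type occurs $m-1=d$ times.

\begin{proposition}\label{prop:sides}
For a flexible cyclic polygon and $s\in E$, the weights of $\Phi_b(s)$ are the numbers $c_S(s)$, where $S$ runs over the sides of type $E$.
\end{proposition}

\begin{proof}
By continuity we may assume that $s$ is not a vertex. Let $f$ be a countable convex combination of the medians from Lemma~\ref{lem:slopes}, chosen so that the open sets on which they have slope in $\Delta^\circ$ cover $\Omega$. Then $F=f-\ip s\cdot$ is strictly decreasing along every chord in the direction $\nu$. It is strictly increasing along the directed sides of types other than $E$.

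Let $S=[w_-,w_+]$ be a side of type $E$, with $w_+-w_-$ a positive multiple of $\nu$. We prolong $S$ to paths $\gamma_S$ and $\gamma_S^*$.
\begin{itemize}
\item If $w_+$ is convex, it lies in $Z_+$. Then $\gamma_S$ ends there, and $\gamma_S^*$ follows the adjacent side. If $w_+$ is reflex, $\gamma_S$ follows the adjacent side, and $\gamma_S^*$ follows the chord that prolongs $S$.
\item At $w_-$ we do the same, with the roles of $\gamma_S$ and $\gamma_S^*$, and of $Z_+$ and $Z_-$, exchanged.
\end{itemize}
After that, $\gamma_S$ ascends along $\partial\Omega$ to $Z_+$ and $\gamma_S^*$ descends to $Z_-$. Then $F>c_S(s)$ on $\gamma_S\setminus S$ and $F<c_S(s)$ on $\gamma_S^*\setminus S$. At $w_+$ the path $\gamma_S$ lies between $\gamma_S^*$ and the exterior, and at $w_-$ the order is reversed. So $\gamma_S\cdot\gamma_S^*=1$. Distinct sides of type $E$ are disjoint, so Lemma~\ref{lem:crossing} applies.
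\end{proof}

\begin{theorem}\label{thm:cyclic}
Let $\Omega$ be a flexible cyclic polygon, and let $\alpha\in\calT$ correspond to a segment of the edge $E$. Then the $d$ roots of $Q$ have the residues $\res_\alpha\omega_z$, $z\in S$, where $S$ runs over the sides of type $E$.

Suppose in addition that for every edge $E$ and every frozen point $s\in E$ the $d$ numbers $c_S(s)$ are distinct. Then $Q=Q_0$, the curve $\hat\calR$ is a connected M-curve, and $p$ has degree $d$. The preimage of $X_0$ is a single oval, along which the residues of $d\zeta_3$ follow the sides of $\Omega$ in their cyclic order. In particular the liquid region is connected.
\end{theorem}

\begin{proof}
Near $\alpha$ the points $z_j$ in \eqref{eq:weights} are continuous functions on $\calR_+$. So on the segment of $\alpha$, the weights of $\Phi_b$ are the affine functions $h(z_j(\alpha))-\ip s{z_j(\alpha)}$. By Proposition~\ref{prop:sides} these are the functions $c_S$, up to order. Comparing slopes shows that $z_j(\alpha)$ lies on the line through the corresponding side $S$. The function $z\mapsto\res_\alpha\omega_z$ is constant on this line, which gives the first claim.

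Along an arc of $X_0\setminus\calT$, the weight on each sheet is constant. If the weights there are distinct, a sheet keeps its side across an arc that corresponds to an inner point of an edge. Across an arc that corresponds to a vertex, it passes to the adjacent side. So one turn around $X_0$ permutes the $d$ sheets cyclically. A trivial factor would be a fixed sheet, which is impossible for $d\ge2$. For $d=1$ it is impossible because no point lies on the lines of all sides.
\end{proof}

For $d=1$ the differential $d\zeta_3$ is determined by its residues and its imaginary periods. This recovers the Aztec diamond theorem of \cite{BB}, and it is also the situation of \cite{BBG}.

\section{Hexagonal Case}

Let $\calT$ consist of three clusters $\alpha,\beta,\gamma$ of $n$ points each, with residue vectors $(1,0)$, $(0,1)$ and $(-1,-1)$. Points of one cluster may coincide, and then all their residues add up. The Newton polygon is a triangle, and $\omega_z$ has the residues $-v$, $u$ and $v-u$. We consider the hexagon
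\[
\mathcal H=\{|v|<a_1,\ |u|<a_2,\ |u-v|<a_3\},
\]
where $a_1,a_2,a_3$ satisfy the strict triangle inequalities. It is cyclic with $d=2$. It is flexible, since the graphs of $h_\pm$ are the two halves of the boundary of a box. We normalize $h_b$ to be odd.

\subsection{The Tripod}
Opposite sides satisfy $c_{-S}=-c_S$. So the harmonic function $\deg_V\Phi$ vanishes on $\partial\Delta$, and hence everywhere. The weights of $\Phi$ are $\pm r$ with $r\ge0$, and $Q=\lambda^2-q$ for a quadratic differential $q$.

Where $r>0$, exactly one of the three nonzero vectors $e\in V$ has $\Phi(e)=r$, and the other two have $\Phi(e)=-r$. We call this vector the \emph{label}. It is locally constant on $\{r>0\}$. So $\Phi$ maps to a tripod, with one leg for each label.

Let $s^*$ be a vertex of $\Delta$ and $F=h_b-\ip{s^*}\cdot$. There are opposite corners $w\in Z_+$ and $-w\in Z_-$ such that $F$ is constant on the sides adjacent to them. Along the two remaining sides, $F$ increases from $F(w)$ to $F(-w)$. So $r(s^*)=F(-w)>0$, and the label at $s^*$ is the path that joins the two neighbors of $-w$. Every side has one end in $Z_+$ and one in $Z_-$, so each $c_S$ changes sign on its edge. We conclude that $r$ has one zero on each edge. These zeros cut $\partial\Delta$ into three arcs $B_1,B_2,B_3$ with three different labels $e_1,e_2,e_3$.

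Along the edge of the $j$-th cluster, $c_S$ changes by $na_j$. So the values of $r$ at the vertices are $n(a_1+a_2-a_3)/2$ and its permutations. We call an arc $\ell$ of $X_0\setminus\calT$ \emph{resonant} if $r$ vanishes on it. In the first cluster this requires
\begin{equation}\label{eq:resonance}
\frac{n(a_1+a_2-a_3)}{2a_1}\in\mathbb Z,
\end{equation}
and similarly in the others.

For a resonant arc $\ell$, let $\eta_\ell$ be the differential on $\calR$ with imaginary periods and the following residues. They have absolute values $a_1,a_2,a_3$ on the three clusters, and they change sign exactly across $\ell$ and across the three arcs between clusters. By resonance their sum is zero. This defines $\eta_\ell$ up to sign.

\subsection{The Three Covers}

\begin{theorem}\label{thm:hex}
For any Harnack data of the hexagonal lattice and any hexagon, the limit shape is given by Theorem~\ref{thm:shape} with $Q_0=\lambda^2-q$. Exactly one of the following holds.
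\begin{itemize}
\item[(i)] \emph{Ramified case.} The cover has exactly two branch points $P_0,\tau P_0$, and $d\zeta_3$ vanishes over them. The only oval with connected preimage is $X_0$.
\item[(ii)] \emph{Unramified case.} There are no branch points, and exactly two ovals $X_0,X_i$ have connected preimage. On $X_i$ the form $\sqrt q$ has three zeros, counted with multiplicity. The integrals $m_1,m_2,m_3$ of $|\sqrt q|$ between consecutive zeros satisfy the weak triangle inequalities.
\item[(iii)] \emph{Split case.} The curve $\hat\calR$ consists of two copies of $\calR$, and $d\zeta_3=\pm\eta_\ell$ for a resonant arc $\ell$. The liquid region has two components, each diffeomorphic to $\calR_+^\circ$.
\end{itemize}
In cases (i) and (ii), the residues of $d\zeta_3$ along $p^{-1}(X_0)$ are $\pm a_1,\pm a_2,\pm a_3$, with signs that alternate from cluster to cluster. Case (iii) holds if and only if $\eta_\ell$ has a zero on $\ell$ for some resonant arc $\ell$.
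\end{theorem}

\begin{proof}
By Theorem~\ref{thm:cyclic}, a trivial factor of $Q$ would give a point with $|v|=a_1$, $|u|=a_2$ and $|u-v|=a_3$. There is no such point, so $Q=Q_0$. Put $N=|\calT|$. Then $q$ has $N$ double poles and $4g-4+2N$ zeros.

Along the ovals, $\eta=\sqrt q$ is locally a real meromorphic form. On an arc of $X_0\setminus\calT$ that is not resonant, each sheet is determined by its weight. As in the proof of Theorem~\ref{thm:cyclic}, the residue of $\eta$ then keeps its sign within a cluster. Between clusters the sheet passes to the adjacent side, and the residue changes sign. We call each of the following a \emph{defect}:
\begin{itemize}
\item a branch point in $\calR_+^\circ$;
\item an oval $X_i$, $i\ge1$, with connected preimage;
\item a resonant arc across which the residue of $\eta$ changes sign.
\end{itemize}
The monodromies of $\eta$ around all ovals and all branch points in $\calR_+^\circ$ have product one. There are three sign changes between clusters, so the number of defects is odd. We now count the zeros of $q$.

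\emph{Branch points.} Each gives a zero in $\calR_+^\circ$ and its conjugate.

\emph{Inner ovals.} If $X_i$ is not a defect, then $\int_{X_i}\eta=0$. So $\eta$ has at least two zeros on $X_i$, and $q$ has at least four.

If $X_i$ is a defect, then $\eta$ has an odd number of zeros on it. Moreover $r=0$ on $X_i$, since $\im\zeta_3$ is constant on the connected preimage and takes both values $\pm\pi r$. Consider the arcs between consecutive zeros, and let $m_j$ be the integrals of $|\eta|$ over them. Next to each arc we have $r>0$ with a constant label. So the inward normal derivative of $\Phi(e)$ is $|\eta|/\pi$ on the arcs with label $e$, and $-|\eta|/\pi$ on the others. By Proposition~\ref{prop:dirichlet}, $\Phi(e)$ is superharmonic at the gas point, so its total flux is at most zero. Hence each $m_j$ is at most the sum of the others. In particular there is more than one arc. So $\eta$ has at least three zeros on $X_i$, and $q$ has at least six.

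\emph{Arcs within clusters.} There are $N-3$ of them. If such an arc $\ell$ is not a defect, then $\eta$ has opposite signs near its two ends. So $q$ has at least two zeros on $\ell$.

If $\ell$ is a defect, then $\eta$ has an even number of zeros on $\ell$. Suppose it has none. Then $r>0$ in a one-sided neighborhood of $\ell$. Near each end of $\ell$, the function $r$ is comparable to the angle measured from $\ell$, so it is also positive in a half-disc around that end. This connects two of the arcs $B_j$ inside $\{r>0\}$, although their labels differ. So $\eta$ has at least two zeros on $\ell$, and $q$ has at least four.

Altogether
\[
4g+2(N-3)+2\,\#\{\text{defects}\}\le4g-4+2N .
\]
So there is exactly one defect, and all the bounds above are attained. The three kinds of defect give the cases (i), (ii) and (iii). In the last case all monodromies are trivial and $\eta=\pm\eta_\ell$, and we have seen that $\eta_\ell$ has a zero on $\ell$.

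Conversely, let $\eta_\ell$ have a zero on the resonant arc $\ell$. Put $c=\frac1\pi\im\int\eta_\ell$, normalized to vanish on $\ell$. Up to sign, its gradient in $s$ is given by \eqref{eq:uv}, so $c$ is Lipschitz on $\Delta$. It is harmonic, and $|c|=r$ on $\partial\Delta$. Choose the sign and the numbering so that $c<0$ on the arcs $B_1,B_2$ adjacent to $s(\ell)$, and $c>0$ on $B_3$.

By the maximum principle, every component of $\{c\ne0\}$ contains one of the $B_j$. At the zero of $\eta_\ell$ there is a sector in which $c>0$. So a path in $\{c>0\}$ joins $s(\ell)$ to $B_3$, and it separates $B_1$ from $B_2$. Thus $\{c\ne0\}$ has three components $U_j\supset B_j$.

Let $r_j=|c|\,1_{U_j}$. It is subharmonic, as one sees by testing the equation for $c$ with $\psi\min(r_j/\eps,1)$ and letting $\eps\to0$. Define a Lipschitz map $\Psi$ by $\Psi(e_j)=2r_j-(r_1+r_2+r_3)$. Then $\deg_V\Psi=0$, and the functions
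\[
\Psi(e_1)=-c-2r_2,\qquad\Psi(e_2)=-c-2r_1,\qquad\Psi(e_3)=c
\]
are superharmonic. By Proposition~\ref{prop:dirichlet}, $\Psi=\Phi$. Hence $q=\eta_\ell^2$, and we are in case (iii).
\end{proof}

\begin{rem}
Case (i) is the admissibility condition of \cite{BB} for ramified covers. For unramified covers, \cite{BB} requires that $\int_R^{R'}d\zeta_3$ vanishes for three pairs $R,R'$ of opposite points on $p^{-1}(X_i)$. This integral is monotone in $R$ between the zeros of $d\zeta_3$. At consecutive zeros it takes the values
\[
m_1-m_2+m_3,\qquad -(m_1+m_2-m_3),\qquad -m_1+m_2+m_3,
\]
followed by their negatives. So that condition is case (ii) with strict triangle inequalities.
\end{rem}

\begin{corollary}
Consider the regular hexagon $a_1=a_2=a_3=1$. If $n$ is odd, then all Harnack data have a cover that is admissible in the sense of \cite{BB}, or a cover of type (ii) with equality in a triangle inequality. If $n$ is even, then on every M-curve the split case holds for a nonempty open set of train track parameters.
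\end{corollary}

\begin{proof}
For odd $n$ there is no resonant arc, by \eqref{eq:resonance}.

For even $n$ the arc $\ell$ from $\alpha_{n/2}$ to $\alpha_{n/2+1}$ is resonant. The form $\eta_\ell$ has residue $1$ at $\alpha_1,\dots,\alpha_{n/2}$ and at the $\beta_j$, and residue $-1$ at the other points. It is positive near both ends of $\ell$. Let the $\gamma_j$ and $\alpha_1,\dots,\alpha_{n/2}$ tend to a point $A$, and the remaining parameters to a point $A'\neq A$. Then $\eta_\ell$ converges to a form with residue $-n/2$ at $A$, which is negative just after $A$. So near this limit $\eta_\ell$ changes sign on $\ell$. This is an open condition, and Theorem~\ref{thm:hex} applies.
\end{proof}

\begin{rem}
As a check, take $g=0$ and $n=2$, with $X_0$ the real line. Put $\alpha_2=-1$, $\beta_j=-t$, $\gamma_j=t$ and $\alpha_1=1$, where $0<t<1$. Then $\ell$ passes through infinity, and
\[
\eta_\ell=\Big(\frac2{x^2-1}-\frac{4t}{x^2-t^2}\Big)dx .
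\]
This form has a zero on $\ell$ exactly when $t\ge\frac12$, that is, when the cross-ratio $(1-t)^2/(1+t)^2$ of the four points is at most $\frac19$. This agrees with the threshold in \cite{CDKL} at which the liquid region separates into two ellipses.
\end{rem}

\end{document}
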